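\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Frob}{\operatorname{Frob}}

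\begin{document}

\title[Integral points on Hilbert modular varieties]{A subpolynomial bound for integral points on Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hilbert modular variety with level structure has $N^{o(1)}$ points over $\Z[1/N]$. In dimension greater than one, the bounds previously available were polynomial in $N$. The result follows from Serre's conjectural bound $O(N^{\epsilon})$ for the number of newforms of level $N$ with Hecke field of bounded degree, which we establish for each fixed residual representation. We also reduce the full conjecture to a count of congruence classes to a fixed modulus. The proofs use pro-$\ell$ Galois groups, an $\ell$-adic determinant method, and isogeny estimates.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field of degree $g$, with ring of integers $\OO_F$. By an \emph{$\OO_F$-variety} we mean an abelian variety $A/\Q$ of dimension $g$ together with a ring homomorphism $\OO_F\to\End_{\Q}(A)$. Isomorphisms and isogenies of $\OO_F$-varieties are defined over $\Q$ and respect the action. We are interested in the number of $\OO_F$-varieties with good reduction outside a given integer $N$.

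For $F=\Q$ these are elliptic curves. Brumer and Silverman \cite{BS} bounded their number by $O(N^{1/2+\epsilon})$, and by $O(N^{\epsilon})$ under standard conjectures. The unconditional exponent was lowered by Helfgott and Venkatesh \cite{HV}. For $g>1$, bounds polynomial in $N$ for the number of abelian varieties of $\GL_2$-type, and for the number of integral points on Hilbert moduli schemes, are due to von K\"anel \cite{vK13,vK21} and to von K\"anel and Kret \cite{vKK}. We show that, in every dimension, a single torsion point over a fixed number field brings the exponent down to zero.

Throughout, $N\geq100$ is an integer with $\omega(N)$ distinct prime factors, and
$$
\Phi(N)=\exp\left(\frac{\log N\,\log\log\log N}{\log\log N}\right)=N^{o(1)}.
$$

\begin{Thm}\label{Thm1}
Let $\lambda$ be a prime of $\OO_F$ and let $L$ be a number field. There is a constant $C=C(F,\lambda,L)$ with the following property. Up to isomorphism, at most $\Phi(N)^C$ $\OO_F$-varieties $A$ have good reduction outside $N$ and a nonzero point of $A[\lambda]$ defined over $L$.
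\end{Thm}

Fix a fractional ideal $\mathfrak c$ of $F$ and an integer $n\geq4$. Let $Y$ be the Hilbert modular scheme over $\Z[1/n]$ which classifies $\mathfrak c$-polarized abelian schemes with real multiplication by $\OO_F$ and a $\mu_n$-level structure \cite{Rap,DP}.

\begin{Cor}\label{CorY}
There is a constant $C=C(F,n)$ such that $\#Y(\Z[1/N])\leq\Phi(N)^C$ whenever $n\mid N$.
\end{Cor}

\begin{Rmk}
If $F=\Q$ and $n=4$, then $Y$ is a projective line with three points removed, and the corollary follows from Evertse's bound for the unit equation \cite{Eve}. For $g>1$, Koecher's principle leaves no nonconstant units on $Y$. The sparsity theorems of \cite{ELV,Mem} answer a different question: they count points of bounded height, whereas Corollary \ref{CorY} counts all integral points as $N$ varies.
\end{Rmk}

By modularity, Theorem \ref{Thm1} is related to a problem of Serre. Let $\NN(N,k,r)$ be the set of normalized newforms of weight $k\geq2$, of any character and of level dividing $N$, whose Hecke field has degree at most $r$. Serre \cite[\S6]{Ser97} considered forms of trivial character, and suggested that for fixed $k$ and $r$ their number is $O(N^\epsilon)$ for every $\epsilon>0$. We refer to the bound
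\begin{equation}\label{Serre}
\#\NN(N,k,r)\ll_{k,r,\epsilon}N^{\epsilon}
\end{equation}
as Serre's conjecture. Equidistribution of Hecke eigenvalues shows that forms of bounded degree have density zero \cite{Ser97,Bin}. Its quantitative versions, such as that of Sarnak and Zubrilina \cite{SZ}, save less than any power of $N$.

Galois representations give another approach. Faltings \cite{Fal} observed that $\ell$-adic representations with given ramification are determined by finitely many Frobenius traces. Serre \cite{Ser85} and Livn\'e \cite{Liv} made this explicit for representations with the same reduction, where the group that matters is a finitely generated pro-$\ell$ group. The Faltings--Serre method compares two representations at a time. Used in this way, it gives only a polynomial bound when $N$ has many prime factors, even under the Generalized Riemann Hypothesis (GRH); see Remark \ref{Rmk-GRH}.

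We compare all the representations at once. Their traces are polynomials in a small number of $\ell$-adically small parameters, namely the matrix entries of generators of the Galois group. This forces a determinant of Fourier coefficients to be divisible by a high power of $\ell$. The parameters are those of Mazur's deformation theory \cite{Maz}, and the divisibility argument is the determinant method of Bombieri and Pila \cite{BP} in the $p$-adic form given by Heath-Brown \cite{HB}. Determinants of Fourier coefficients were used earlier to bound congruence numbers, by Murty \cite{Mur} and von K\"anel \cite[\S5]{vK13}. Table \ref{Table} compares the resulting bounds.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|c|c|}
\hline
objects counted & source & bound & GRH\\ \hline
points of $Y(\Z[1/N])$ & \cite{vKK} & $N^{O(1)}$ & no\\
 & Corollary \ref{CorY} & $N^{o(1)}$ & no\\ \hline
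forms in $\NN(N,k,r)$ with a & Remark \ref{Rmk-GRH} & $(\log N)^{O(\omega(N))}$ & yes\\
fixed residual representation & Theorem \ref{Thm2} & $(2+\log N/\omega(N))^{O(\omega(N))}$ & no\\ \hline
any class in $\NN(N,k,r)$ modulo $\ell^m$ & Theorem \ref{Thm3} & $2N^{O((\log m)/m)}$ & no\\ \hline
\end{tabular}
\medskip
\caption{Comparison of bounds}\label{Table}
\end{table}

To state the results on newforms, fix a prime $\ell$ and an embedding $\overline\Q\to\overline\Q_\ell$. A newform $f$ then has a semisimple residual representation $\overline\rho_f:G_\Q\to\GL_2(\overline\F_\ell)$. Given a number field $L$, we call $f$ \emph{$L$-trivial} if $\overline\rho_f$ is trivial on $G_L$. The forms with a given residual representation are all $L$-trivial for one field $L$.

\begin{Thm}\label{Thm2}
There is a constant $C=C(k,r,\ell,L)$ such that the number of $L$-trivial forms in $\NN(N,k,r)$ is at most
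$$
\left(2+\frac{\log N}{\omega(N)}\right)^{C\omega(N)}.
$$
In particular this number is at most $\Phi(N)^{O(1)}$, and it is at most $(\log N)^{O(1)}$ when $\omega(N)$ is bounded.
\end{Thm}

\begin{Rmk}
A form of squarefree level and trivial character with reducible $\overline\rho_f$ is $\Q(\mu_\ell)$-trivial. So Serre's bound holds for the forms of squarefree level and trivial character that are Eisenstein modulo a given prime.
\end{Rmk}

The constant in Theorem \ref{Thm2} depends on $L$. Passing to a higher power of $\ell$ removes this dependence. Call $f,f'\in\NN(N,k,r)$ \emph{congruent modulo $\ell^m$} if $a_p(f)-a_p(f')\in\ell^m\overline\Z_\ell$ for all primes $p\nmid N\ell$.

\begin{Thm}\label{Thm3}
There is a constant $C=C(k,r,\ell)$ such that, for all $m\geq2$, every congruence class modulo $\ell^m$ in $\NN(N,k,r)$ has at most $2N^{C(\log m)/m}$ elements.
\end{Thm}

Thus for every $\epsilon>0$ there is a modulus, independent of $N$, for which all congruence classes have at most $2N^\epsilon$ elements. Recall the \emph{discriminant multiplicity conjecture} of Duke \cite[\S3]{Duk} and Ellenberg and Venkatesh \cite[Conj.~1.3]{EV}: for every $n$, the number of fields of degree $n$ and discriminant $\Delta$ is $O_{n,\epsilon}(|\Delta|^\epsilon)$.

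\begin{Cor}\label{CorSerre}
Fix $k$, $r$ and $\ell$.
\begin{enumerate}
\item Serre's conjecture \eqref{Serre} holds if and only if, for each fixed $m$ and $\epsilon>0$, the set $\NN(N,k,r)$ meets $O(N^\epsilon)$ congruence classes modulo $\ell^m$.
\item The discriminant multiplicity conjecture implies \eqref{Serre}. It also implies that there are $O_{F,\epsilon}(N^\epsilon)$ isomorphism classes of $\OO_F$-varieties with good reduction outside $N$.
\end{enumerate}
\end{Cor}

\begin{Rmk}
We do not prove \eqref{Serre} in full, nor Theorem \ref{Thm1} without the torsion point. In both cases what is missing is a bound for the number of Galois representations to a fixed modulus. Theorems \ref{Thm1}, \ref{Thm2} and \ref{Thm3} are unconditional.
\end{Rmk}

The paper is organized as follows. Sections \ref{sec-reps} and \ref{sec-groups} contain what we need about Galois representations and pro-$\ell$ Galois groups. In Section \ref{sec-det} we state the main counting inequality, Theorem \ref{Thm-det}, deduce Theorem \ref{Thm2} from it, and then prove it. In Section \ref{sec-cong} we turn congruences between Fourier coefficients into congruences between matrices, which gives Theorem \ref{Thm3} and Corollary \ref{CorSerre}. In Section \ref{sec-main} we bound the size of an isogeny class and prove Theorem \ref{Thm1} and Corollary \ref{CorY}.

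\subsection*{Notation}
\begin{itemize}
\item $\overline\Q$ is the algebraic closure of $\Q$ in $\C$, and $G_L=\Gal(\overline\Q/L)$ for a number field $L$. The class group of $L$ is $\Cl(L)$.
\item $v$ is the valuation on $\overline\Q_\ell$ with $v(\ell)=1$. The valuation of a vector or a matrix is the least valuation of an entry.
\item $E\subset\overline\Q_\ell$ is the compositum of the finitely many extensions of $\Q_\ell$ of degree at most $r$. It has ring of integers $\OO$, uniformizer $\varpi$ and residue field $\F$. These depend only on $r$ and $\ell$.
\item $X=k(N\ell)^4$.
\item $\tau(\cdot)$ is the number of divisors of an integer or of an integral ideal, and $\Nm$ is the absolute norm of a fractional ideal.
\item $C,C_1,C_2,\dots$ are positive constants. They may depend on the data fixed in the statement being proved, but not on $N$.
\end{itemize}

\section{Background on Galois representations}\label{sec-reps}

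\subsection{Newforms}

Let $f=\sum a_n(f)q^n\in\NN(N,k,r)$ have character $\varepsilon_f$. The coefficients $a_n(f)$ are algebraic integers, so they lie in $\OO$. The form $f$ has at most $r$ Galois conjugates, and they belong to $\NN(N,k,r)$.

\begin{Prop}[Deligne \cite{Del71,Del74}, Ribet \cite{Rib77}]\label{Prop-Deligne}
There is a continuous irreducible representation $\rho_f:G_\Q\to\GL_2(E)$, unramified outside $N\ell$, such that
$$
\tr\rho_f(\Frob_p)=a_p(f),\qquad \det\rho_f(\Frob_p)=\varepsilon_f(p)p^{k-1}\qquad(p\nmid N\ell).
$$
A complex conjugation has eigenvalues $1$ and $-1$ in $\rho_f$. Moreover $|a_n(f)|\leq\tau(n)n^{(k-1)/2}\leq n^k$.
\end{Prop}

By compactness $\rho_f$ is conjugate to a representation with values in $\GL_2(\OO)$. We call such a conjugate an \emph{integral model} of $\rho_f$. The semisimplification of its reduction is $\overline\rho_f$.

The next proposition is what keeps our determinants from vanishing.

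\begin{Prop}\label{Prop-indep}
Let $f_1,\dots,f_M\in\NN(N,k,r)$ be distinct. There are positive integers $n_1,\dots,n_M\leq X$, all prime to $N\ell$, such that $\det(a_{n_j}(f_i))\neq0$. In particular $M\leq X$.
\end{Prop}

\begin{proof}
Put $f_i^\flat=\sum_{(n,N\ell)=1}a_n(f_i)q^n$. By \cite[Lemma 4.6.5]{Miy}, this is a cusp form of weight $k$ on $\Gamma_1(N^2\ell^2)$. It is nonzero, and it is an eigenvector of $T_p$ with eigenvalue $a_p(f_i)$ for every $p\nmid N\ell$. These systems of eigenvalues are distinct by strong multiplicity one, so the $f_i^\flat$ are linearly independent.

The index of $\Gamma_1(N^2\ell^2)$ in $\mathrm{SL}_2(\Z)$ is at most $(N\ell)^4$. By the valence formula, a nonzero linear combination of the $f_i^\flat$ has a nonzero coefficient of index at most $X$. Hence the matrix $(a_n(f_i))$, with $n\leq X$ prime to $N\ell$, has rank $M$.
\end{proof}

\subsection{Abelian varieties with real multiplication}

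Let $A$ be an $\OO_F$-variety. For each prime $\mathfrak l$ of $\OO_F$, the rational Tate module $V_{\mathfrak l}(A)$ has dimension $2$ over $F_{\mathfrak l}$, and its determinant is the cyclotomic character \cite{Rib76}. For a prime $p$ of good reduction, the trace of $\Frob_p$ on $V_{\mathfrak l}(A)$, for $\mathfrak l\nmid p$, is an element $a_p(A)\in F$ independent of $\mathfrak l$.

\begin{Prop}\label{Prop-modular}
Fix an embedding $\sigma:F\to\overline\Q$. There is a positive integer $b=b(g)$ such that the following hold.
\begin{enumerate}
\item If $A$ has good reduction outside $N$, there is a form $f_A\in\NN(N^b,2,g)$ with $a_p(f_A)=\sigma(a_p(A))$ for all $p\nmid N$.
\item If $f_A=f_{A'}$, then $A$ and $A'$ are isogenous as $\OO_F$-varieties.
\end{enumerate}
\end{Prop}

\begin{proof}
By \cite[\S2]{Rib92}, $A$ is $\Q$-isogenous to a power of a $\Q$-simple variety $B$, where $K=\End_\Q(B)\otimes\Q$ is a field of degree $\dim B$ and is identified with a subfield of $F$. The space $W=\Hom_\Q(B,A)\otimes\Q$ has dimension one over $F$, and $V_\ell(A)=W\otimes_KV_\ell(B)$. By \cite[Thm.~4.4]{Rib92} and the theorem of Khare and Wintenberger \cite{KW}, $B$ is isogenous to the variety attached to a newform of weight $2$ with Hecke field isomorphic to $K$. A suitable conjugate $f_A$ of this newform has the required coefficients. Its level divides the conductor of $A$ by \cite{Car}, and the exponents in that conductor are bounded in terms of $g$ by \cite{BK}. This proves (1).

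If $f_A=f_{A'}$, then $V_\ell(A)$ and $V_\ell(A')$ are isomorphic $(F\otimes\Q_\ell)[G_\Q]$-modules, since they are semisimple and have the same traces. Faltings' isogeny theorem \cite{Fal} gives a nonzero $\OO_F$-linear homomorphism $A\to A'$ over $\Q$. The Lie algebra of its image is a nonzero $F$-vector space, so the image has dimension $g$.
\end{proof}

We also need a bound for the degrees of isogenies. The isogeny in the next statement need not be $\OO_F$-linear.

\begin{Prop}\label{Prop-MW}
Let $A$ be an $\OO_F$-variety with good reduction outside $N$, and let $A'$ be $\Q$-isogenous to $A$. There is a $\Q$-isogeny $A'\to A$ of degree at most $N^C$, where $C=C(g)$.
\end{Prop}

\begin{proof}
The isogeny theorem of Masser and W\"ustholz \cite{MW} (see also \cite[Thm.~1.4]{GR}) gives a $\Q$-isogeny of degree at most $C_1\max(1,h(A))^{C_2}$, where $h(A)$ is the stable Faltings height. Since $A$ is of $\GL_2$-type, von K\"anel's theorem \cite[Thm.~A]{vK21} gives $h(A)\leq N^{C_3}$. The three constants depend only on $g$.
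\end{proof}

\section{Background on pro-$\ell$ Galois groups}\label{sec-groups}

Let $L/\Q$ be a Galois extension of degree $n$. Let $L^{(N)}$ be the maximal pro-$\ell$ extension of $L$ unramified outside the places above $N\ell\infty$. It is Galois over $\Q$, and we put
$$
\Pi(L,N)=\Gal(L^{(N)}/\Q).
$$
If $f\in\NN(N,k,r)$ is $L$-trivial, then $G_L$ acts unipotently on the reduction of any integral model of $\rho_f$. So $\rho_f(G_L)$ is a pro-$\ell$ group, and $\rho_f$ factors through $\Pi(L,N)$. The following two lemmas are standard.

\begin{Lem}\label{Lem-gens}
The group $\Pi(L,N)$ can be topologically generated by
$$
\dim_{\F_\ell}\bigl(\Cl(L)/\ell\Cl(L)\bigr)+n(\omega(N)+4)
$$
elements.
\end{Lem}

\begin{proof}
By the Burnside basis theorem, the pro-$\ell$ group $\Gal(L^{(N)}/L)$ needs as many generators as its maximal elementary abelian quotient $P$. By class field theory, the quotient of $P$ by its inertia subgroups is $\Cl(L)/\ell\Cl(L)$. Inertia is cyclic at the archimedean places and at the places not above $\ell$, and at most $n(\omega(N)+1)$ of these places ramify. At a place $w\mid\ell$, inertia in $P$ is a quotient of the local units modulo $\ell$th powers, so its dimension is at most $[L_w:\Q_\ell]+1$. These places contribute at most $2n$ generators. Finally we add lifts of the $n$ elements of $\Gal(L/\Q)$.
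\end{proof}

\begin{Lem}\label{Lem-disc}
Suppose that $L$ is unramified outside $N\ell$. Then the discriminant $\Delta_L$ divides $(N\ell)^{e}$ for an integer $e=e(n)$, and $\Pi(L,N)$ can be topologically generated by at most $C\log N$ elements, where $C=C(n,\ell)$.
\end{Lem}

\begin{proof}
The first assertion is Hensel's bound for the different; see \cite[\S1]{Ser81}. By Minkowski's theorem, each ideal class contains an integral ideal of norm at most $|\Delta_L|^{1/2}$. There are at most $a^n$ ideals of norm $a$. Hence $\#\Cl(L)\leq|\Delta_L|^{(n+1)/2}$, and the second assertion follows from Lemma \ref{Lem-gens}.
\end{proof}

\section{The determinant method and proof of Theorem \ref{Thm2}}\label{sec-det}

This section is built around the following inequality. We first deduce Theorem \ref{Thm2} from it, and prove it in Subsection \ref{sec-pf-det}.

\begin{Thm}\label{Thm-det}
Let $f_1,\dots,f_M\in\NN(N,k,r)$ be distinct, and let $\rho_i$ be an integral model of $\rho_{f_i}$. Suppose that
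\begin{enumerate}
\item all the $\rho_i$ factor through one quotient of $G_\Q$ that is topologically generated by $t$ elements;
\item for some real $\mu>0$, we have $v(\rho_i(s)-\rho_1(s))\geq\mu$ for all $i$ and all $s\in G_\Q$.
\end{enumerate}
Then
$$
M<2\binom{4t+D}{D},\qquad\text{where}\quad D=\left\lfloor\frac{2r(k+1)\log X}{\mu\log\ell}\right\rfloor.
$$
\end{Thm}

We will estimate the binomial coefficient as follows. If $x\geq x_0\geq0$ and $y\geq y_0\geq 0$, with $x_0,y_0$ integers and $x,y>0$, then
\begin{equation}\label{binom}
\binom{x_0+y_0}{x_0}\leq\bigl(e(1+y/x)\bigr)^{x}.
\end{equation}
Indeed, with $z=x/(x+y)$ the binomial theorem bounds the left side by $z^{-x_0}(1-z)^{-y_0}\leq z^{-x}(1-z)^{-y}$, and $(1-z)^{-y}=(1+x/y)^y\leq e^x$.

\subsection{Proof of Theorem \ref{Thm2}}

Enlarging $L$, we may assume that it is Galois over $\Q$. Write $\omega=\omega(N)$. By Lemma \ref{Lem-gens}, the group $\Pi=\Pi(L,N)$ is topologically generated by $t\leq C_1\omega$ elements.

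Choose an integral model for each $L$-trivial form in $\NN(N,k,r)$. Its reduction is a continuous homomorphism $\Pi\to\GL_2(\F)$, and there are at most $(\#\F)^{4t}$ of these. The forms which give the same homomorphism satisfy the hypotheses of Theorem \ref{Thm-det} with $\mu=v(\varpi)$, so that $D\leq C_2\log N$. By \eqref{binom} with $x=4C_1\omega$ and $y=C_2\log N$, the number of $L$-trivial forms is at most
$$
2\left(e\cdot\#\F\cdot\Bigl(1+\frac{C_2\log N}{4C_1\omega}\Bigr)\right)^{4C_1\omega}\leq\left(2+\frac{\log N}{\omega}\right)^{C\omega}.
$$
For fixed $N$, the function $x\log(2+(\log N)/x)$ increases with $x>0$. Since $\omega\ll\log N/\log\log N$, the right side is at most $\Phi(N)^{O(1)}$. \qed

\begin{Rmk}\label{Rmk-GRH}
For comparison, here is what one obtains from two forms at a time. Under GRH, distinct forms in $\NN(N,k,r)$ have different coefficients at some prime $p\nmid N\ell$ of size $(\log N)^{O(1)}$; compare \cite[\S8]{Ser81}. They are therefore incongruent modulo $\ell^m$ for some $\ell^m=(\log N)^{O(1)}$. Counting homomorphisms $\Pi\to\GL_2(\OO/\ell^m)$ then gives $(\log N)^{O(\omega(N))}$. This is a power of $N$ when $N$ is the product of the first $\omega$ primes.
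\end{Rmk}

\subsection{Proof of Theorem \ref{Thm-det}}\label{sec-pf-det}

Keep the hypotheses of the theorem, and put $d=4t$ and $B=\binom{d+D}{D}$. We regard $\OO^M$ as an $\OO$-algebra under componentwise operations. For $n$ prime to $N\ell$, let
$$
\mathbf a_n=(a_n(f_1),\dots,a_n(f_M))\in\OO^M.
$$

\begin{Lem}\label{Lem-param}
There are $x_1,\dots,x_d\in\OO^M$, each of valuation at least $\mu$, such that the subalgebra $R=\OO[x_1,\dots,x_d]$ contains $\mathbf a_n$ for all $n$ prime to $N\ell$.
\end{Lem}

\begin{proof}
Let $\rho=(\rho_1,\dots,\rho_M):G_\Q\to\GL_2(\OO^M)$. By hypothesis (1), there are $s_1,\dots,s_t\in G_\Q$ whose images topologically generate $\rho(G_\Q)$. View $\rho_1(s_j)$ as a matrix over $\OO^M$ through the diagonal embedding. Let $x_1,\dots,x_d$ be the entries of the matrices $\rho(s_j)-\rho_1(s_j)$. They have valuation at least $\mu$ by hypothesis (2).

The algebra $R$ is an $\OO$-submodule of $\OO^M$, so it is closed. Thus $\rho(G_\Q)\cap M_2(R)$ is a closed submonoid of a profinite group, hence a closed subgroup. It contains each $\rho(s_j)$, so it is all of $\rho(G_\Q)$. In particular $R$ contains the trace and the determinant of $\rho(\Frob_p)$ for $p\nmid N\ell$. The Hecke relations
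$$
\mathbf a_{p^{j+1}}=\tr\rho(\Frob_p)\,\mathbf a_{p^j}-\det\rho(\Frob_p)\,\mathbf a_{p^{j-1}},\qquad \mathbf a_{nn'}=\mathbf a_n\mathbf a_{n'}\quad\text{if }(n,n')=1
$$
now give the lemma.
\end{proof}

\begin{Lem}\label{Lem-div}
Every $M\times M$ matrix $Q$ whose columns lie in $R$ satisfies
$$
v(\det Q)\geq(M-B)(D+1)\mu.
$$
\end{Lem}

\begin{proof}
Write each column as a polynomial in $x_1,\dots,x_d$ with coefficients in $\OO$, and separate the monomials of degree at most $D$ from the others. This gives a decomposition $Q=Q'+Q''$ over $\OO$. The columns of $Q'$ lie in the span of $B$ vectors, and $v(Q'')\geq(D+1)\mu$. Expand $\det Q$ by multilinearity in the columns. A term with more than $B$ columns from $Q'$ is zero. Every other term has at least $M-B$ columns from $Q''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-det}]
The Hecke fields of the $f_i$ may generate a field of very large degree. To obtain a rational integer, extend $f_1,\dots,f_M$ to a list $f_1,\dots,f_{M'}$ of all their Galois conjugates, without repetition. Then $M'\leq rM$. By Proposition \ref{Prop-indep} we have $M'\leq X$, and there are $n_1,\dots,n_{M'}\leq X$ prime to $N\ell$ with
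$$
\Delta=\det\bigl(a_{n_j}(f_i)\bigr)_{1\leq i,j\leq M'}\neq0.
$$
The group $G_\Q$ permutes the rows of this matrix, whose entries are algebraic integers. So $\Delta^2$ is a nonzero rational integer. By Proposition \ref{Prop-Deligne},
$$
|\Delta|\leq M'!\,X^{kM'}\leq X^{(k+1)rM}.
$$
It follows that
\begin{equation}\label{upper}
v(\Delta)\leq\frac{\log|\Delta|}{\log\ell}\leq\frac{r(k+1)M\log X}{\log\ell}.
\end{equation}

Now take the Laplace expansion of $\Delta$ along its first $M$ rows. By Lemmas \ref{Lem-param} and \ref{Lem-div}, every $M\times M$ minor formed from these rows has valuation at least $(M-B)(D+1)\mu$. The complementary minors lie in $\OO$. If $M\geq2B$, the definition of $D$ therefore gives
$$
v(\Delta)\geq\frac M2(D+1)\mu>\frac{r(k+1)M\log X}{\log\ell},
$$
which contradicts \eqref{upper}. Hence $M<2B$.
\end{proof}

\section{Congruences to a fixed modulus and proof of Theorem \ref{Thm3}}\label{sec-cong}

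When the residual representation varies, Lemma \ref{Lem-disc} only bounds the number of generators by $O(\log N)$. Sorting the forms by their reductions, as in the proof of Theorem \ref{Thm2}, could then cost a power of $N$. We avoid this loss by choosing all the integral models together.

\subsection{From traces to matrices}

The next lemma uses the coordinates of Wiles' pseudo-representations \cite{Wil}. It allows $\ell=2$ and reducible residual representations.

\begin{Lem}\label{Lem-models}
Let $\mu\geq1$ and $m\geq3\mu+8$ be integers. If $f_1,\dots,f_M\in\NN(N,k,r)$ are congruent modulo $\ell^m$, then the $\rho_{f_i}$ have integral models that are all equal modulo $\ell^\mu$.
\end{Lem}

\begin{proof}
Put $n=\mu+2$, so that $m-2\geq3n$. Fix a complex conjugation $c$, and choose bases in which
$$
\rho_{f_i}(c)=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\rho_{f_i}(s)=\begin{pmatrix}\alpha_i(s)&\beta_i(s)\\ \gamma_i(s)&\delta_i(s)\end{pmatrix}.
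$$
By the Chebotarev density theorem, the traces of the $\rho_{f_i}$ are congruent modulo $\ell^m$ on $G_\Q$. The diagonal entries are $\frac12(\tr\rho_{f_i}(s)\pm\tr\rho_{f_i}(cs))$. So they lie in $\ell^{-1}\OO$ and are independent of $i$ modulo $\ell^{m-1}\OO$. Consequently the functions
$$
y_i(s,s')=\beta_i(s)\gamma_i(s')=\alpha_i(ss')-\alpha_i(s)\alpha_i(s')
$$
take values in $\ell^{-2}\OO$ and are independent of $i$ modulo $\ell^{3n}\OO$. They are not identically zero, by irreducibility. Let
$$
\nu_i=\min v(y_i)=\min v(\beta_i)+\min v(\gamma_i).
$$
Conjugation by a diagonal matrix multiplies $\beta_i$ by an arbitrary element of $E^\times$, and $\gamma_i$ by its inverse. We use this freedom in two cases.

Suppose that $\nu_1\geq2n$. Then $\nu_i\geq2n$ for all $i$. Rescale so that $\min v(\beta_i)=n$. Both $\beta_i$ and $\gamma_i$ then take values in $\ell^n\OO$.

Suppose that $\nu_1<2n$, and that this minimum is attained at $(s_0,s_0')$. Then $\nu_i=\nu_1$ for all $i$, and the minimum is attained at the same pair. Rescale so that $\beta_i(s_0)=1$. Then
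$$
\gamma_i(s)=y_i(s_0,s)\in\ell^{-2}\OO,\qquad \beta_i(s)=\frac{y_i(s,s_0')}{y_i(s_0,s_0')}\in\OO.
$$
Hence $v(\gamma_i(s)-\gamma_1(s))\geq3n$ and $v(\beta_i(s)-\beta_1(s))\geq3n-\nu_1>n$.

In both cases the matrices $\rho_{f_i}(s)$ lie in $\ell^{-2}M_2(\OO)$ and are independent of $i$ modulo $\ell^nM_2(\OO)$. The lattice $\Lambda=\sum_s\rho_{f_1}(s)\OO^2$ is stable under $\rho_{f_1}$ and satisfies $\OO^2\subset\Lambda\subset\ell^{-2}\OO^2$. Thus
$$
(\rho_{f_i}(s)-\rho_{f_1}(s))\Lambda\subset\ell^{n-2}\OO^2\subset\ell^\mu\Lambda.
$$
So $\Lambda$ is stable under every $\rho_{f_i}$, and a basis of $\Lambda$ gives the required models.
\end{proof}

\subsection{Proof of Theorem \ref{Thm3}}

For $2\leq m\leq10$ the theorem follows from the bound $\#\NN(N,k,r)\leq X$. Assume that $m\geq11$, and put $\mu=\lfloor(m-8)/3\rfloor\geq m/13$.

Let $f_1,\dots,f_M$ be the elements of a congruence class modulo $\ell^m$, and take the integral models of Lemma \ref{Lem-models}. Let $L$ be the field cut out by their common reduction modulo $\varpi$. It is unramified outside $N\ell$ and has degree at most $\#\GL_2(\F)$. All the models factor through $\Pi(L,N)$. By Lemma \ref{Lem-disc}, Theorem \ref{Thm-det} applies with
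$$
4t\leq C_1\log N,\qquad D\leq\frac{C_1\log N}{m},
$$
where $C_1$ depends only on $k$, $r$ and $\ell$. Using \eqref{binom} with $x=(C_1\log N)/m$ and $y=C_1\log N$, we obtain
$$
M<2\bigl(e(1+m)\bigr)^{(C_1\log N)/m}\leq2N^{C(\log m)/m}.
$$
\qed

\begin{proof}[Proof of Corollary \ref{CorSerre}]
Let $s_m(N)$ be the number of congruence classes modulo $\ell^m$ in $\NN(N,k,r)$. Part (1) follows from
$$
s_m(N)\leq\#\NN(N,k,r)\leq2N^{C(\log m)/m}s_m(N).
$$

For (2), fix $m$. The congruence class of $f$ is determined by the reduction $G_\Q\to\GL_2(\OO/\ell^m)$ of an integral model. This reduction cuts out a field of bounded degree that is unramified outside $N\ell$, and each such field arises from boundedly many homomorphisms. By Lemma \ref{Lem-disc}, its discriminant divides a bounded power of $N\ell$. So the discriminant has size $N^{O(1)}$ and takes $N^{o(1)}$ values. The discriminant multiplicity conjecture now gives $s_m(N)=N^{o(1)}$, and \eqref{Serre} follows from (1). The assertion about $\OO_F$-varieties follows from \eqref{Serre}, Proposition \ref{Prop-modular} and Proposition \ref{Prop-class} below.
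\end{proof}

\section{Proof of Theorem \ref{Thm1}}\label{sec-main}

Theorem \ref{Thm2} will bound the number of isogeny classes, so it remains to bound the size of each class. Proposition \ref{Prop-MW} by itself gives a polynomial bound. Using complex conjugation, we reduce this to a bound for a divisor function.

\subsection{The size of an isogeny class}

\begin{Prop}\label{Prop-class}
Let $A$ be an $\OO_F$-variety with good reduction outside $N$. Up to isomorphism, the number of $\OO_F$-varieties isogenous to $A$ is at most $\exp(C\log N/\log\log N)$, where $C=C(F)$.
\end{Prop}

Let $H=H_1(A(\C),\Q)$ and $\Lambda_0=H_1(A(\C),\Z)$. The space $H$ has dimension $2$ over $F$, and $H\otimes_FF_{\mathfrak l}=V_{\mathfrak l}(A)$ for every prime $\mathfrak l$ of $\OO_F$.

\begin{Def}
An $\OO_F$-lattice $\Lambda\subset H$ is \emph{admissible} if its completion $\Lambda_{\mathfrak l}\subset V_{\mathfrak l}(A)$ is stable under $G_\Q$ for every $\mathfrak l$.
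\end{Def}

An admissible lattice $\Lambda$ determines an $\OO_F$-variety $A_\Lambda$, with an $\OO_F$-linear quasi-isogeny to $A$ over $\Q$ that identifies $H_1(A_\Lambda(\C),\Z)$ with $\Lambda$. Every $\OO_F$-variety isogenous to $A$ arises in this way, and $A_{x\Lambda}\simeq A_\Lambda$ for $x\in F^\times$. So it is enough to count admissible lattices modulo $F^\times$.

Complex conjugation on $A(\C)$ acts on $H$ and commutes with $\End_\Q(A)$. Let $H^+$ and $H^-$ be its eigenspaces. Under the identification $H\otimes\R=\operatorname{Lie}(A)\otimes\C$, multiplication by $\sqrt{-1}$ interchanges $H^+\otimes\R$ and $H^-\otimes\R$, and it commutes with $\End_\Q(A)$. Hence $H^+$ and $H^-$ both have dimension one over $F$, and
\begin{equation}\label{dets}
{\det}_\Q(\phi\mid H^+)={\det}_\Q(\phi\mid H^-)\qquad\text{for all }\phi\in\End_\Q(A)\otimes\Q.
\end{equation}
For an $\OO_F$-lattice $\Lambda$, put $\Lambda^\pm=\Lambda\cap H^\pm$. There are fractional ideals $\mathfrak a^\pm$ with $\Lambda^\pm=\mathfrak a^\pm\Lambda_0^\pm$. We define
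$$
\mathfrak r(\Lambda)=\mathfrak a^+(\mathfrak a^-)^{-1}.
$$

\begin{Lem}\label{Lem-fibre}
The number of $\OO_F$-lattices modulo $F^\times$ with a given value of $\mathfrak r(\Lambda)$ is bounded in terms of $F$.
\end{Lem}

\begin{proof}
After scaling, $\mathfrak a^-$ lies in a fixed set of representatives of $\Cl(F)$. Then $\mathfrak a^-$ and $\mathfrak r(\Lambda)$ determine $\Lambda'=\Lambda^+\oplus\Lambda^-$. Since $\Lambda'\subset\Lambda\subset\frac12\Lambda'$, the lattice $\Lambda$ is determined by a subgroup of $(\Z/2\Z)^{2g}$.
\end{proof}

Let $\kappa=N^{C_1}$, with $C_1\geq1$, be the bound of Proposition \ref{Prop-MW}.

\begin{Lem}\label{Lem-norm}
Every admissible lattice satisfies $\kappa^{-1}\leq\Nm\mathfrak r(\Lambda)\leq\kappa$.
\end{Lem}

\begin{proof}
A $\Q$-isogeny $A_\Lambda\to A$ of degree at most $\kappa$ gives an invertible element $\phi\in\End_\Q(A)\otimes\Q$ such that $\phi\Lambda\subset\Lambda_0$, with index at most $\kappa$. Since $\phi$ preserves $H^\pm$, the group $\Lambda_0^\pm/\phi\Lambda^\pm$ embeds in $\Lambda_0/\phi\Lambda$. Its order is
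$$
n^\pm=|{\det}_\Q(\phi\mid H^\pm)|\cdot\Nm\mathfrak a^\pm,
$$
and $1\leq n^\pm\leq\kappa$. By \eqref{dets}, $\Nm\mathfrak r(\Lambda)=n^+/n^-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-class}]
Admissibility is checked one prime at a time, and the exponent of $\mathfrak l$ in $\mathfrak r(\Lambda)$ depends only on $\Lambda_{\mathfrak l}$. Given admissible lattices $\Lambda_1,\dots,\Lambda_j$, form a new lattice as follows. At each $\mathfrak l$, take a completion among those of $\Lambda_0,\Lambda_1,\dots,\Lambda_j$ for which this exponent is largest. The completions agree at almost all $\mathfrak l$, so this defines an admissible lattice. Its invariant $\mathfrak r$ is the least common multiple of the numerators of $\mathfrak r(\Lambda_1),\dots,\mathfrak r(\Lambda_j)$. By Lemma \ref{Lem-norm}, this least common multiple has norm at most $\kappa$.

The bound does not depend on $j$. So there is an integral ideal $\mathfrak b^+$ of norm at most $\kappa$ that is divisible by the numerator of $\mathfrak r(\Lambda)$ for every admissible $\Lambda$. Taking smallest exponents instead gives an ideal $\mathfrak b^-$ with the same property for denominators. Thus $\mathfrak r(\Lambda)$ takes at most
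$$
\tau(\mathfrak b^+)\tau(\mathfrak b^-)\leq\tau(\Nm\mathfrak b^+)^g\,\tau(\Nm\mathfrak b^-)^g\leq\exp\left(\frac{C_2\log\kappa}{\log\log\kappa}\right)
$$
values, by the classical bound for the divisor function. Lemma \ref{Lem-fibre} completes the proof.
\end{proof}

\subsection{Counting $\OO_F$-varieties and integral points}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $\ell$ be the prime below $\lambda$. Enlarging $L$, we may assume that it contains $\mu_\ell$. Choose $\sigma:F\to\overline\Q$ so that its composite with $\overline\Q\to\overline\Q_\ell$ induces $\lambda$.

Let $A$ be as in the theorem. The group $G_L$ fixes a nonzero vector in the two-dimensional $\OO_F/\lambda$-space $A[\lambda]$, and it acts with trivial determinant. So it acts unipotently, and the form $f_A\in\NN(N^b,2,g)$ of Proposition \ref{Prop-modular} is $L$-trivial. By that proposition and Theorem \ref{Thm2}, the varieties under consideration lie in at most
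$$
\left(2+\frac{b\log N}{\omega(N)}\right)^{C_1\omega(N)}\leq\Phi(N)^{C_2}
$$
isogeny classes. By Proposition \ref{Prop-class}, each isogeny class contains at most $\Phi(N)^{C_3}$ isomorphism classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorY}]
Since $Y$ is separated, $Y(\Z[1/N])$ embeds in $Y(\Q)$. A point in the image is the isomorphism class of a triple, consisting of an $\OO_F$-variety $A$ with good reduction outside $N$, a $\mathfrak c$-polarization, and an $\OO_F$-linear embedding $\mathfrak d^{-1}\otimes\mu_n\to A[n]$. Here $\mathfrak d$ is the different of $F$. For a prime $\lambda\mid n$, the embedding gives a nonzero point of $A[\lambda]$ over $\Q(\mu_n)$. So Theorem \ref{Thm1} bounds the number of possible $A$ by $\Phi(N)^{C_1}$.

Two $\mathfrak c$-polarizations of $A$ differ by a totally positive unit, and the automorphism $u\in\OO_F^\times$ of $A$ changes a polarization by $u^2$. Hence there are at most $2^g$ polarizations up to isomorphism. For each of them, the number of level structures is bounded in terms of $g$ and $n$.
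\end{proof}

\end{document}
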